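\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,natbib}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\KL{\mathrm{KL}}
\def\done{\hfill$\square$}

\begin{document}

\title{Dimension-Free Mean-Field Approximation\\ under Dependence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Marginal likelihoods, free energies and tail probabilities are often approximated by optimizing over exponential tilts of a reference measure. For a few product measures, the error is known to be at most a constant times the Gaussian width of the gradients of the log-likelihood. However, many reference measures have dependent coordinates, and the general bounds available for them grow with the diameter of the support. We determine which reference measures satisfy a bound in terms of the width alone. If $\sigma^2$ is the largest variance of a unit linear form under any exponential tilt, the best constant always lies between $\sigma/4$ and $\sqrt3\,\sigma$. The main difficulty is that there are no independent coordinates to induct on. We work instead with a Markov chain on the cells of an optimal transport partition of Gaussian space. The same argument shows that every $1$-sub-Gaussian vector is dominated in convex order by $\sqrt3$ times a standard normal vector, improving on the constant $2\sqrt2$, and that the accompanying deviation bound has the exact Gaussian exponent.
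\end{abstract}

\noindent{\it Keywords: convex order, Gaussian width, nonlinear large deviations, semi-log-concavity, sub-Gaussian comparison, variational inference.}

\section{Introduction}\label{sec:intro}

Many quantities in statistics and probability have the form $\log\E[e^{f(X)}]$, where $X\in\R^d$ has a reference distribution $P$. When $P$ is a prior and $f$ is a log-likelihood, this is a log marginal likelihood. When $f$ is a smoothed indicator of a constraint, it governs a tail probability. It can rarely be computed when $d$ is large.

A standard remedy uses the exponential tilts of $P$. We assume throughout that $\Lambda(\theta)=\log\E[e^{\theta'X}]$ is finite for all $\theta\in\R^d$. Let $P_\theta$ have density $e^{\theta'x-\Lambda(\theta)}$ with respect to $P$, and let $m_\theta=\nabla\Lambda(\theta)$ be its mean. The \emph{mean-field approximation} and its error are
\begin{align*}
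M(f)=\sup_{\theta}\left\{f(m_\theta)-\KL(P_\theta\|P)\right\},\qquad \Delta(f)=\log\E[e^{f(X)}]-M(f).
\end{align*}
Here $\KL$ is relative entropy, and $\KL(P_\theta\|P)=\Lambda^*(m_\theta)$, where a star denotes the convex conjugate. The error vanishes when $f$ is affine, so it should be small when the gradients of $f$ lie in a small set $T$. A natural measure of size is the Gaussian width $w(T)=\E[\sup_{t\in T}t'G]$, where $G\sim\text{normal}(0,I_d)$.

Consider, for instance, a regression in which the active covariates are known to form a spanning tree of a graph. A uniform prior on trees is far from a product measure, but its tilts are weighted spanning tree measures, for which $\Lambda$ and $m_\theta$ are easy to compute. To justify the approximation in such a problem we would like a bound on $\Delta(f)$ that (i) allows dependence under $P$, (ii) allows an arbitrary nonlinear $f$, and (iii) is a constant multiple of $w(T)$, with no factor that grows with $d$. The bounds we are aware of meet at most two of these requirements.

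One line of work treats product measures. \cite{CD} bounded the error on the discrete cube through covering numbers of $T$, and \cite{Austin} and \cite{Yan} allowed more general factors. \cite{Eldan18} introduced the Gaussian width and obtained, on the cube, an error of order $d^{2/3}w(T)^{1/3}$ for functions with bounded discrete derivatives. These results meet (ii) only. \cite{Aug20} removed independence: when the support of $P$ has diameter $D$, the error is at most of order $(Dw(T))^{2/3}$. This does not meet (iii), because $D$ is typically of order $\sqrt d$.

A second line of work gives dimension-free bounds for particular measures. For the normal distribution such a bound follows from the inequality of \cite{McM} for the Wills functional, in the form given by \cite{Vitale}; see also \cite{EL}. \cite{Aug21} proved one for the uniform measure on the cube, with the smaller Rademacher width in place of $w(T)$. For quadratic $f$ and product measures there are also the bounds of \cite{JKR} and \cite{Eldan20}. These results do not meet (i). To our knowledge, it has remained open which reference measures satisfy a bound of type (iii).

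A third line of work does allow dependence, but concerns expectations of convex functions. \cite{vH}, building on \cite{Tal} and \cite{Liu}, showed that if $\Lambda(\theta)\le|\theta|^2/2$, then $\E[f(X)]\le\E[f(\kappa G)]$ for all convex $f$, where $\kappa$ is universal; see also \cite{ST}. This comparison is an ingredient in the solution of Talagrand's convexity problem \citep{HST}. The best $\kappa$ is $\sqrt{\pi/2}$ when $d=1$ \citep{Zhang}. In general, \cite{KCA} showed that it lies between $1.328$ and $2\sqrt2$, and they conjectured an inequality that would give $\pi/\sqrt2\approx2.22$. Their approach through estimation in Gaussian noise is developed further in arXiv:2612.49174.

We characterize the reference measures for which (ii) and (iii) hold, and we identify the best constant for every $P$ up to a factor of $4\sqrt3$. The inequality behind this also gives $\kappa\le\sqrt3$. Table~\ref{tab:prev} places the first result among earlier ones. Section~\ref{sec:class} introduces the relevant class of measures, and Section~\ref{sec:prop} states the results. Section~\ref{sec:con} constructs the Markov chain on which the proofs rest. Section~\ref{sec:app} returns to the regression example, and Section~\ref{sec:disc} describes what remains open. The appendix contains all proofs.

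\begin{table}[ht]
\centering\footnotesize
\begin{tabular}{lccc}
\textbf{Bound on $\Delta(f)$} & \textbf{Dependent $P$} & \textbf{General $f$} & \textbf{Of order $w(T)$}\\ \hline\hline
\cite{CD}, \cite{Eldan18} & & \checkmark & \\
\cite{Aug20} & \checkmark & \checkmark & \\
\cite{Aug21} & & \checkmark & \checkmark\\
Theorem~\ref{thm:mf} & \checkmark & \checkmark & \checkmark\\ \hline
\end{tabular}
\caption{Scope of several mean-field error bounds.}\label{tab:prev}
\end{table}

\section{Semi-Log-Concave Measures}\label{sec:class}

Define
\[
\sigma^2(P)=\sup_{\theta\in\R^d}\ \sup_{|u|=1}\ \mathrm{Var}_{P_\theta}(u'X).
\]
This is the Lipschitz constant of $\nabla\Lambda$. Measures for which it is bounded are called \emph{semi-log-concave} \citep{ES}. In each of the following families it is bounded independently of $d$.

\paragraph{Independent Blocks:} If $X$ consists of independent blocks, each supported on a set of diameter at most $D_0$, then $\sigma(P)\le D_0/2$.

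\paragraph{Strongly Log-Concave Measures:} If $P$ has density $e^{-V}$ with $\nabla^2V\succeq\alpha I_d$, then $\sigma^2(P)\le1/\alpha$ by the variance inequality of \cite{BL}.

\paragraph{High Temperature Ising Models:} Let $P(x)\propto\exp\{x'Jx/2\}$ on $\{-1,1\}^d$, with $0\preceq J\prec I_d$. The Poincar\'e inequality of \cite{EKZ}, applied to linear functions, gives $\sigma^2(P)\le1/(1-\|J\|_{\mathrm{op}})$.

\paragraph{Negatively Dependent Subsets:} Let $P$ be a strongly Rayleigh measure on the vectors in $\{0,1\}^d$ with exactly $k$ ones. Examples are uniform $k$-subsets and uniform spanning trees. Every tilt has nonpositive correlations \citep{BBL}, and the rows of its covariance matrix sum to zero. The diagonal entries are at most $1/4$, so $\sigma^2(P)\le1/2$ by Gershgorin's theorem.

\paragraph{Relationship to Sub-Gaussian Vectors:} We call $X$ \emph{$1$-sub-Gaussian} if $\Lambda(\theta)\le|\theta|^2/2$ for all $\theta$. By Taylor's theorem, $\pm(X-m_\theta)/\sigma(P)$ is $1$-sub-Gaussian under every $P_\theta$. A sub-Gaussian bound under $P$ alone does not control $\sigma(P)$. A centered law on two points at distance $D$ has $\sigma(P)=D/2$, yet it is $1$-sub-Gaussian when one of the points is sufficiently unlikely.

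\section{Properties}\label{sec:prop}

\subsection{Mean-Field Error}

Let $K$ be the closed convex hull of the support of $P$. We say that $f:K\to\R$ \emph{has slopes in} a compact set $T\subset\R^d$ if
\[
f(x)-f(y)\le\max_{t\in T}t'(x-y)\qquad\text{for all }x,y\in K.
\]
This holds when $f$ is continuously differentiable and $\nabla f(K)\subset T$. Let $c(P)\in[0,\infty]$ be the smallest constant such that $\Delta(f)\le c(P)w(T)$ for all such pairs $(f,T)$. Let $P_f$ be the probability measure proportional to $e^fP$.

\begin{theorem}\label{thm:mf}
For every $d$ and every $P$,
\[
\tfrac14\,\sigma(P)\le c(P)\le\sqrt3\,\sigma(P).
\]
If $\sigma=\sigma(P)$ is finite and $f$ has slopes in $T$, then moreover
\[
|\Delta(f)|\le\sqrt3\,\sigma w(T)\qquad\text{and}\qquad\inf_\theta\KL(P_\theta\|P_f)\le2\sqrt3\,\sigma w(T).
\]
\end{theorem}

Thus a family of reference measures satisfies a dimension-free Gaussian width bound if and only if it is uniformly semi-log-concave. The theorem also gives a nonlinear large deviation bound.

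\begin{proposition}\label{prop:ld}
Suppose that $\sigma=\sigma(P)$ is finite and that $f$ has slopes in $T$. Let $r\in\R$ and $\delta>0$. If $\varphi\in[0,\infty)$ satisfies $\KL(P_\theta\|P)\ge\varphi$ whenever $f(m_\theta)\ge r$, then
\[
P\{f(X)\ge r+\delta\}\le\exp\left\{-\varphi\left(1-\sqrt3\,\sigma\,w(T\cup\{0\})/\delta\right)\right\}.
\]
\end{proposition}

\subsection{Maxima of Likelihood Ratios}

The upper bounds above come from the following inequality.

\begin{theorem}\label{thm:max}
Let $\Psi:\R^d\to\R$ be convex with a $\sigma^2$-Lipschitz gradient, and suppose that $\Lambda\le\Psi$. Then for all $t_1,\dots,t_N\in\R^d$ and $b_1,\dots,b_N\in\R$,
\begin{align}\label{eq:max}
\log\E\Big[\exp\max_i\{t_i'X-\Psi(t_i)+b_i\}\Big]\le\E\Big[\max_i\{\sqrt3\,\sigma\,t_i'G+b_i\}\Big].
\end{align}
\end{theorem}

Monotone convergence extends \eqref{eq:max} to countable families. Taking $\Psi=\Lambda$, $b_i=0$ and a countable dense subset of $T$ gives
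\begin{align}\label{eq:sht}
\log\E\Big[\sup_{t\in T}e^{t'X-\Lambda(t)}\Big]\le\sqrt3\,\sigma(P)\,w(T).
\end{align}
The left side is the minimax regret of the model $\{P_t:t\in T\}$ under logarithmic loss. For standard normal $P$ and convex $T$ it is the logarithm of the Wills functional of a dilate of $T$, and the inequality holds with $1$ in place of $\sqrt3$ \citep{McM,Vitale,Mou}.

\subsection{Convex Order and Concentration}

The choice $\Psi(\theta)=|\theta|^2/2$ requires no assumption on the tilts of $P$.

\begin{theorem}\label{thm:cx}
Let $X$ be $1$-sub-Gaussian and let $f:\R^d\to\R$ be convex. Then
\[
\E[f(X)]\le\E[f(\sqrt3\,G)].
\]
If $f$ is also $1$-Lipschitz, then for all $r\ge0$,
\[
P\left\{f(X)\ge\E[f(\sqrt3\,G)]+r\right\}\le e^{-r^2/2}.
\]
\end{theorem}

The exponent $r^2/2$ cannot be improved, as a normal $X$ and a linear $f$ show. The lack of normality affects only the centering.

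\section{Construction}\label{sec:con}

\subsection{Cells}

Fix $N\ge2$ distinct points $t_1,\dots,t_N\in\R^d$ and a probability vector $\pi$ with positive entries. For $v\in\R^N$, define
\[
F(v)=\E\Big[\max_i\{t_i'G+v_i\}\Big],\qquad C_i(v)=\{g:t_i'g+v_i\ge t_j'g+v_j\text{ for all }j\},
\]
and let $p_i(v)$ be the probability that $G\in C_i(v)$. Ties have probability zero, so $F$ is convex and differentiable with gradient $p$. Also, $F(v)\ge\max_iv_i$.

Let $\mu$ be a probability vector with positive entries. The function $\mu'v-F(v)$ is unchanged when a constant is added to all entries of $v$, and it is at most $\mu'v$ when $\max_iv_i=0$. It therefore attains its maximum, and any maximizer satisfies $p(v)=\mu$.

Choose $v^0$ with $p(v^0)=\pi$ and write $C_i=C_i(v^0)$. These are the cells of the optimal transport from the normal distribution to $\sum_i\pi_i\delta_{t_i}$ \citep{AHA}. Their centroids are $z_i=\E[G\mid G\in C_i]$.

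\subsection{A Markov Chain on the Cells}

Let $\phi$ be the standard normal density. For $i\ne j$ and $\chi\in\R^N$, set
\[
a_{ij}=\frac1{|t_i-t_j|}\int_{C_i\cap C_j}\phi\,d\mathcal H^{d-1},\qquad(L\chi)_i=\frac1{\pi_i}\sum_{j\ne i}a_{ij}(\chi_i-\chi_j),
\]
where $\mathcal H^{d-1}$ is surface measure. We let $L$ act coordinatewise on arrays of vectors such as $t=(t_i)$ and $z=(z_i)$. For such arrays we write $\langle t,z\rangle=\sum_i\pi_it_i'z_i$ and $\|t\|^2=\langle t,t\rangle$. Since $a_{ij}=a_{ji}\ge0$, the operator $L$ is self-adjoint and positive semidefinite for this inner product.

The matrices $R_s=e^{-sL}$ are the transition matrices of a Markov chain that is reversible with respect to $\pi$. Let $\mu^j_s$ be row $j$ of $R_s$, and let
\[
I(s)=\sum_j\pi_j\KL(\mu^j_s\|\pi)
\]
be the information that the stationary chain retains about its starting state.

\begin{proposition}\label{prop:chain}
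The centroids satisfy $z=Lt$, and
\[
\int_0^\infty\Big\{I(s)+\tfrac12\|R_sz\|^2\Big\}\,ds\le\langle t,Lt\rangle.
\]
\end{proposition}

Theorem~\ref{thm:max} is then proved in three steps.
\begin{enumerate}
\item Fix the law of the maximizing index and pass to the least favorable $t$. The conditional means of $X$ then equal $\nabla\Psi(t_i)+\sqrt3\,\sigma z_i$.
\item Use $\Lambda\le\Psi$ to show that, if the inequality failed, the chain would retain a large amount of information.
\item Integrate over time and compare with Proposition~\ref{prop:chain}.
\end{enumerate}

Several ingredients have precedents. Fixing the law of the index follows \cite{Liu} and \cite{vH}. Bounding conditional means by information along a family of channels is the method of \cite{KCA}, who use additive Gaussian noise. The weights $a_{ij}$ form the Hessian in semi-discrete optimal transport \citep{KMT}, which \cite{DM} study using log-concavity. Proposition~\ref{prop:chain} is a discrete counterpart of the analysis of mirror Langevin dynamics by \cite{AC}. The passage from \eqref{eq:sht} to a general $f$ follows \cite{Aug20,Aug21}.

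\section{Application}\label{sec:app}

We now take up the example of Section~\ref{sec:intro}. Suppose that $y\sim\text{normal}(Ax,I_n)$, where $x\in\{0,1\}^d$ has exactly $k$ ones. Let the prior $P$ be strongly Rayleigh, for instance uniform on the spanning trees of a connected graph with $d$ edges and $k+1$ vertices.

Let $B$ be $A'A$ with its diagonal set to zero. Since $x_j^2=x_j$, the log-likelihood agrees on the support of $P$ with $f(x)=f_0+h'x-x'Bx/2$, for a constant $f_0$ and a vector $h$. This function has slopes in $T=h-BK$. Every point of $K$ has norm at most $\sqrt k$, so
\[
w(T)\le\sqrt k\,\E|BG|\le\sqrt k\,\|B\|_F.
\]
Here $P_f$ is the posterior distribution and $\sigma^2(P)\le1/2$. Theorem~\ref{thm:mf} gives, for every $y$,
\[
\left|\log p(y)-M(f)\right|\le\sqrt{3k/2}\,\|B\|_F,\qquad\inf_\theta\KL(P_\theta\|P_f)\le\sqrt{6k}\,\|B\|_F.
\]

With the same estimate of $w(T)$, the diameter bound of \cite{Aug20} is of order $(k\|B\|_F)^{2/3}$. Both bounds are $o(k)$ exactly when $\|B\|_F^2=o(k)$. Throughout that range the new bound is smaller by a diverging factor, of order $(k/\|B\|_F^2)^{1/6}$.

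\section{Discussion}\label{sec:disc}

The accuracy of the mean-field approximation, measured against Gaussian width, is determined up to a universal factor by the largest variance of an exponential tilt. Neither independence nor bounded support is needed.

We have not determined the best numerical constants. Any constant that can replace $\sqrt3$ in Theorem~\ref{thm:max} can also replace it in Theorem~\ref{thm:cx}, and so is at least $1.328$ \citep{KCA}. The optimal sub-Gaussian comparison constant is therefore between $1.328$ and $1.733$, and its value remains open. Also, the Rademacher width used by \cite{Aug21} on the cube can be smaller than $w(T)$ by an unbounded factor, so Theorem~\ref{thm:mf} does not contain that result. It would be useful to know which dependent measures allow a similar refinement.

\appendix

\section{Information Retained by the Chain}

We use the notation of Section~\ref{sec:con}. We also use the theorem of \cite{Pre}: integrating a log-concave function over some of its variables gives a log-concave function of the others. Two lemmas precede the proof of Proposition~\ref{prop:chain}.

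\begin{lemma}\label{lem:cell}
The centroids satisfy $z=Lt$, the chain is irreducible, and
\begin{align}\label{eq:cell}
\log\frac{p_i(v^0+\chi)}{\pi_i}\le(L\chi)_i\qquad\text{for all }\chi\in\R^N\text{ and all }i.
\end{align}
\end{lemma}

\noindent{\it Proof.} Let $\ell_i(g)=t_i'g+v_i^0$. For fixed $i$, the hyperplanes $\{\ell_i=\ell_j\}$, $j\ne i$, are distinct. Otherwise three of the functions $\ell_i$ would agree on a hyperplane. One of them would then be a strict convex combination of the other two, and its cell would have probability zero.

Up to $\mathcal H^{d-1}$-null sets, the boundary of $C_i$ is thus the disjoint union of the sets $C_i\cap C_j$, with outward normals $(t_j-t_i)/|t_j-t_i|$. Because $\nabla\phi(g)=-g\phi(g)$, the divergence theorem gives
\[
\pi_iz_i=\int_{C_i}g\,\phi(g)\,dg=\sum_{j\ne i}a_{ij}(t_i-t_j).
\]
This is $z=Lt$.

Next, write
\[
C_i(v^0+\lambda\chi)=\bigcap_{j\ne i}\left\{g:(t_j-t_i)'g\le v^0_i-v^0_j+\lambda(\chi_i-\chi_j)\right\}.
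\]
These constraints are jointly linear in $(g,\lambda)$, so $\lambda\mapsto p_i(v^0+\lambda\chi)$ is log-concave by Pr\'ekopa's theorem. The $j$th bounding hyperplane moves outward at speed $(\chi_i-\chi_j)/|t_i-t_j|$. The slabs swept out by two distinct hyperplanes overlap in a set of probability $O(\lambda^2)$. Hence the derivative at $\lambda=0$ is the sum of the contributions of the facets, which is
\[
\sum_{j\ne i}a_{ij}(\chi_i-\chi_j)=\pi_i(L\chi)_i.
\]
A concave function lies below its tangent line, and this gives \eqref{eq:cell}.

Finally, suppose that the graph with edges $\{a_{ij}>0\}$ were disconnected, and let $\chi$ be the indicator of a component. Then $L\chi=0$, so \eqref{eq:cell} gives $p_i(v^0+\lambda\chi)\le\pi_i$ for all $i$ and $\lambda$. This is impossible, because the total probability of the cells in that component tends to one as $\lambda\to\infty$. \done

\begin{lemma}\label{lem:ent}
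Let $\mu=p(v^0+\psi)$ have positive entries, and let $m=\sum_i\mu_iz_i$. Then
\[
\sum_i\mu_i(L\psi)_i\ge\KL(\mu\|\pi)+\tfrac12|m|^2.
\]
\end{lemma}

\noindent{\it Proof.} Set $\chi_i=\psi_i-m't_i$ and $\nu=p(v^0+\chi)$. Then $C_i(v^0+\chi)=C_i(v^0+\psi)+m$. Thus $\mu$ and $\nu$ are the probabilities that $G$ and $G-m$ assign to the same partition, and the data processing inequality gives $\KL(\mu\|\nu)\le|m|^2/2$.

Since $z=Lt$, we have $(L\chi)_i=(L\psi)_i-m'z_i$. Averaging \eqref{eq:cell} with respect to $\mu$,
\[
\sum_i\mu_i(L\psi)_i-|m|^2\ge\sum_i\mu_i\log\frac{\nu_i}{\pi_i}=\KL(\mu\|\pi)-\KL(\mu\|\nu)\ge\KL(\mu\|\pi)-\tfrac12|m|^2.
\]
\done

\subsection{Proof of Proposition~\ref{prop:chain}}

On the set of probability vectors, define the convex function
\[
\mathcal D(\mu)=\sup_{\psi\in\R^N}\left\{\mu'\psi-F(v^0+\psi)+F(v^0)\right\}.
\]
The choice $\psi=0$ and the bound $F(v)\ge\mu'v$ show that
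\begin{align}\label{eq:D}
0\le\mathcal D(\mu)\le F(v^0)-\mu'v^0.
\end{align}

Fix $j$. By irreducibility, $\mu_s^j$ has positive entries for $s>0$. Hence $s\mapsto\mathcal D(\mu^j_s)$ is locally Lipschitz on $(0,\infty)$. Let $s$ be a point of differentiability, and let $\psi$ attain the supremum at $\mu_s^j$, so that $p(v^0+\psi)=\mu_s^j$. The function $r\mapsto\mathcal D(\mu^j_r)-(R_r\psi)_j$ has a minimum at $r=s$. Together with Lemma~\ref{lem:ent}, this gives
\[
-\frac{d}{ds}\mathcal D(\mu_s^j)=(R_sL\psi)_j\ge\KL(\mu_s^j\|\pi)+\tfrac12|(R_sz)_j|^2.
\]

Integrate over $[\epsilon,\tau]$ and average over $j$ with weights $\pi_j$. Since $\sum_j\pi_j\mu^j_\epsilon=\pi$, \eqref{eq:D} yields
\[
\int_\epsilon^\tau\Big\{I(s)+\tfrac12\|R_sz\|^2\Big\}ds\le F(v^0)-\pi'v^0=\langle t,z\rangle=\langle t,Lt\rangle.
\]
Let $\epsilon\to0$ and $\tau\to\infty$. \done

\section{Maxima of Likelihood Ratios}

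We may assume that $\Psi$ is strongly convex and $\sigma>0$. Indeed, we can prove \eqref{eq:max} for $\Psi+\epsilon|\cdot|^2/2$ and $\sigma^2+\epsilon$, and then let $\epsilon\to0$. Replacing $X$, $\Psi$ and $t_i$ by $X/\sigma$, $\Psi(\cdot/\sigma)$ and $\sigma t_i$, we may also assume that $\sigma=1$. Both assumptions are in force in this section.

For a probability vector $\pi$ with positive entries, consider measurable functions $q_1,\dots,q_N\ge0$ on $\R^d$ with $\sum_iq_i=1$ and $\E[q_i(G)]=\pi_i$. Let $\mathcal Z$ be the set of arrays $(\E[Gq_i(G)]/\pi_i)_i$ obtained from such functions. It is convex, and it is compact because the set of such $q$ is weak-$*$ compact. Let
\[
\Gamma(t)=\max_{\zeta\in\mathcal Z}\langle t,\zeta\rangle.
\]
For any $b\in\R^N$ and any $\zeta\in\mathcal Z$ obtained from $q$,
\begin{align}\label{eq:Gam}
\langle t,\zeta\rangle+\pi'b=\E\Big[\sum_iq_i(G)(t_i'G+b_i)\Big]\le\E\Big[\max_i\{t_i'G+b_i\}\Big].
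\end{align}
If the $t_i$ are distinct and $b=v^0$, equality holds exactly when each $q_i$ is almost everywhere the indicator of $C_i$. In that case the array $z$ of centroids is the only element of $\mathcal Z$ that attains $\Gamma(t)$.

\begin{lemma}\label{lem:fin}
Let $x_1,\dots,x_N\in\R^d$ and $\eta\in\R^N$ satisfy
\begin{align}\label{eq:adm}
\Psi^*\Big(\sum_i\mu_ix_i\Big)\le\KL(\mu\|\pi)+\mu'\eta
\end{align}
for every probability vector $\mu$. Then for every array $t$,
\[
\mathcal J(t):=\langle t,x\rangle-\sum_i\pi_i\Psi(t_i)-\sqrt3\,\Gamma(t)\le\pi'\eta.
\]
\end{lemma}

\noindent{\it Proof.} We use induction on $N$. If $N=1$, then $\Gamma=0$ and $\mathcal J(t)\le\Psi^*(x_1)\le\eta_1$. Let $N\ge2$. Because $\Psi$ is strongly convex, $\mathcal J$ attains its maximum, and we may take $t$ to be a maximizer.

Suppose first that $t_i=t_j$ for some $i\ne j$. Merge the two indices by adding their masses and replacing their values of $x$ and $\eta$ by $\pi$-weighted averages. Condition \eqref{eq:adm} is inherited, as we see by splitting the merged entry of $\mu$ in the ratio $\pi_i:\pi_j$. The value $\Gamma(t)$ is unchanged, since the functions $q_i$ and $q_j$ can be added together, or split in that same ratio. Thus $\mathcal J(t)$ and $\pi'\eta$ are unchanged, and the induction hypothesis applies.

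Now suppose that the $t_i$ are distinct, and construct $z$, $L$, $R_s$ and $I(s)$ from $t$ and $\pi$. Set $y_i=\nabla\Psi(t_i)$. Since $t$ is a maximizer, $(x-y)/\sqrt3$ is a subgradient of the support function $\Gamma$ at $t$. It is therefore an element of $\mathcal Z$ that attains $\Gamma(t)$, so it equals $z$. This gives
\begin{align}\label{eq:foc}
x-y=\sqrt3\,Lt,\qquad\mathcal J(t)=\sum_i\pi_i\{t_i'y_i-\Psi(t_i)\}.
\end{align}

Because $\nabla\Psi$ is $1$-Lipschitz, $\Psi(\theta)\le\Psi(t_i)+y_i'(\theta-t_i)+|\theta-t_i|^2/2$. For any $u\in\R^d$, the choice $\theta=t_i+u-y_i$ in $\Psi^*(u)\ge\theta'u-\Psi(\theta)$ then gives
\[
\Psi^*(u)\ge t_i'y_i-\Psi(t_i)+\tfrac12|u-y_i+t_i|^2-\tfrac12|t_i|^2.
\]
Take $u=(R_sx)_j$ and average over $i$ with respect to $\mu_s^j$. By Jensen's inequality, the average of $|u-y_i+t_i|^2$ is at least $|(R_s(x-y+t))_j|^2$. Next average over $j$ with respect to $\pi$, and bound the left side by \eqref{eq:adm} with $\mu=\mu^j_s$. Using \eqref{eq:foc} and $\sum_j\pi_j\mu^j_s=\pi$, we obtain
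\[
I(s)+\pi'\eta\ge\mathcal J(t)+\tfrac12\|R_s(t+\sqrt3\,Lt)\|^2-\tfrac12\|t\|^2.
\]
Integrating over $s\in[0,1]$ and applying Proposition~\ref{prop:chain},
\[
2\{\pi'\eta-\mathcal J(t)\}\ge\int_0^1\Big\{\|R_s(t+\sqrt3\,Lt)\|^2+\|R_sLt\|^2\Big\}ds-\|t\|^2-2\langle t,Lt\rangle.
\]

By the spectral theorem, the right side equals $\langle t,\omega(2L)t\rangle$, where $\omega(0)=0$ and
\[
\omega(\lambda)=(1+\sqrt3\,\lambda+\lambda^2)\frac{1-e^{-\lambda}}{\lambda}-1-\lambda\qquad\text{for }\lambda>0.
\]
The inequality $e^\lambda\ge1+\lambda+\lambda^2/2$ gives $(1-e^{-\lambda})/\lambda\ge(1+\lambda/2)/(1+\lambda+\lambda^2/2)$. Therefore
\[
\omega(\lambda)\ge\frac{(\sqrt3-3/2)\lambda+(\sqrt3-1)\lambda^2/2}{1+\lambda+\lambda^2/2}\ge0,
\]
and so $\mathcal J(t)\le\pi'\eta$. \done

\subsection{Proof of Theorem~\ref{thm:max}}

Let $h(x)=\max_i\{t_i'x-\Psi(t_i)+b_i\}$, and let $\iota(x)$ be the smallest maximizing index. Let $Z=\E[e^{h(X)}]$ and $Q=e^hP/Z$. Set $\pi_i=Q(\iota=i)$ and discard the indices with $\pi_i=0$, which can only decrease the right side of \eqref{eq:max}. Define
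\[
x_i=\E_Q[X\mid\iota=i],\qquad\eta_i=\E_Q[h(X)-\log Z\mid\iota=i].
\]
These are finite because $\Lambda$ is finite everywhere.

For a probability vector $\mu$, the mixture $Q_\mu=\sum_i\mu_iQ(\cdot\mid\iota=i)$ has mean $\sum_i\mu_ix_i$ and density $(\mu_\iota/\pi_\iota)e^h/Z$ with respect to $P$. For every $\theta$, the inequalities $\Lambda\le\Psi$ and $\KL(Q_\mu\|P_\theta)\ge0$ give
\[
\theta'\sum_i\mu_ix_i-\Psi(\theta)\le\KL(Q_\mu\|P)=\KL(\mu\|\pi)+\mu'\eta.
\]
Hence \eqref{eq:adm} holds. By the definition of $\eta$ and Lemma~\ref{lem:fin},
\[
\log Z=\langle t,x\rangle-\sum_i\pi_i\Psi(t_i)+\pi'b-\pi'\eta\le\sqrt3\,\Gamma(t)+\pi'b.
\]
Applying \eqref{eq:Gam} to the array $\sqrt3\,t$ completes the proof. \done

\subsection{Proof of Theorem~\ref{thm:cx}}

Write $f(x)=\sup_{i\ge1}\{t_i'x+b_i\}$, using supporting affine functions at a countable dense set of points. Let $f_N$ be the maximum of the first $N$ of them, and let $\rho_N=\max_{i\le N}|t_i|$. Theorem~\ref{thm:max} with $\Psi=|\cdot|^2/2$, applied to $\lambda t_i$ and $\lambda b_i$ for $\lambda>0$, gives
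\[
\log\E[e^{\lambda f_N(X)}]\le\lambda\E[f_N(\sqrt3\,G)]+\lambda^2\rho_N^2/2.
\]
The left side is at least $\lambda\E[f_N(X)]$. Dividing by $\lambda$ and letting $\lambda\to0$, and then $N\to\infty$, proves the first claim by monotone convergence.

If $f$ is $1$-Lipschitz, then $\rho_N\le1$. We let $N\to\infty$ for fixed $\lambda$ and apply Markov's inequality with $\lambda=r$. \done

\section{Mean-Field Error}

The lower bound on $c(P)$ needs a lemma on one-dimensional tilts. We write $\E_\theta$ for expectation under $P_\theta$, and $\mathrm{TV}$ for total variation distance.

\begin{lemma}\label{lem:mad}
Let $u$ be a unit vector. If $\E_\theta|u'(X-m_\theta)|\le\alpha$ for all $\theta$, then $\mathrm{Var}_{P_\theta}(u'X)\le8(e^{4/3}-1)\alpha^2$ for all $\theta$.
\end{lemma}

\noindent{\it Proof.} We may assume that $\alpha>0$. Fix $\theta$, and let $\xi=u'X$, $n(r)=u'm_{\theta+ru}$ and $\delta=1/(2\alpha)$. The density $\rho_r$ of $P_{\theta+ru}$ with respect to $P$ satisfies $\partial_r\rho_r=(\xi-n(r))\rho_r$. Hence $\mathrm{TV}(P_\theta,P_{\theta+ru})\le\alpha|r|/2\le1/4$ for $|r|\le\delta$. For these $r$,
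\[
\tfrac34|n(r)-n(0)|\le\E\Big[\min(\rho_0,\rho_r)\big(|\xi-n(0)|+|\xi-n(r)|\big)\Big]\le2\alpha.
\]
It follows that
\[
\log\E_\theta[e^{\pm\delta(\xi-n(0))}]=\int_0^{\pm\delta}\{n(r)-n(0)\}\,dr\le4/3.
\]
Since $\cosh a\ge1+a^2/2$, we conclude that $\delta^2\,\mathrm{Var}_{P_\theta}(\xi)/2\le e^{4/3}-1$. \done

\subsection{Proof of Theorem~\ref{thm:mf}}

\paragraph{Upper Bound on $c(P)$:} Let $\sigma=\sigma(P)$ be finite, and let $f$ have slopes in $T$. We may replace $T$ by its convex hull, which has the same width. Given $x\in K$, let $\theta$ maximize $t'x-\Lambda(t)$ over $t\in T$. The first-order condition says that $\max_{t\in T}t'(x-m_\theta)=\theta'(x-m_\theta)$. Since $\KL(P_\theta\|P)=\theta'm_\theta-\Lambda(\theta)$,
\[
f(x)\le f(m_\theta)+\theta'(x-m_\theta)\le M(f)+\max_{t\in T}\{t'x-\Lambda(t)\}.
\]
Exponentiating, taking expectations and using \eqref{eq:sht} gives $\Delta(f)\le\sqrt3\,\sigma w(T)$.

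\paragraph{Two-Sided Error and Relative Entropy:} If $\sigma=0$, then $P$ is a point mass and the claims are trivial. Otherwise $(m_\theta-X)/\sigma$ is $1$-sub-Gaussian under $P_\theta$, and Theorem~\ref{thm:cx} gives
\[
f(m_\theta)-\E_\theta[f(X)]\le\E_\theta\Big[\max_{t\in T}t'(m_\theta-X)\Big]\le\sqrt3\,\sigma w(T).
\]
We also have $\KL(P_\theta\|P_f)=\log\E[e^{f(X)}]-\E_\theta[f(X)]+\KL(P_\theta\|P)$. Therefore
\[
0\le\inf_\theta\KL(P_\theta\|P_f)\le\Delta(f)+\sqrt3\,\sigma w(T).
\]
Together with the upper bound on $\Delta(f)$, this proves both claims.

\paragraph{Lower Bound on $c(P)$:} Let $c=c(P)$ be finite. Fix $\theta$, a unit vector $u$ and $\delta>0$. Take
\[
T=\{\theta,\theta+\delta u\},\qquad f(x)=\max_{t\in T}\{t'x-\Lambda(t)\}.
\]
Then $f$ has slopes in $T$, and $w(T)=\delta/\sqrt{2\pi}$. Because $f\le\Lambda^*$, we have $M(f)\le0$. Because $e^f$ is the larger of two densities, $\E[e^{f(X)}]=1+\mathrm{TV}(P_\theta,P_{\theta+\delta u})$. Thus
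\[
\log\{1+\mathrm{TV}(P_\theta,P_{\theta+\delta u})\}\le c\,\delta/\sqrt{2\pi}.
\]
By dominated convergence, $\mathrm{TV}(P_\theta,P_{\theta+\delta u})/\delta\to\E_\theta|u'(X-m_\theta)|/2$ as $\delta\to0$. So Lemma~\ref{lem:mad} applies with $\alpha=c\sqrt{2/\pi}$, and
\[
\sigma^2(P)\le\frac{16(e^{4/3}-1)}{\pi}\,c^2\le16c^2.
\]
\done

\subsection{Proof of Proposition~\ref{prop:ld}}

Let $\lambda=\varphi/\delta$ and $h=\lambda\min\{f-r-\delta,0\}$. Since $h(x)-h(y)\le\lambda\max\{f(x)-f(y),0\}$, the function $h$ has slopes in $\lambda(T\cup\{0\})$.

If $f(m_\theta)\ge r$, then $h(m_\theta)\le0$ and $\KL(P_\theta\|P)\ge\varphi$. Otherwise $h(m_\theta)\le-\varphi$. Hence $M(h)\le-\varphi$, and Theorem~\ref{thm:mf} gives
\[
P\{f(X)\ge r+\delta\}\le\E[e^{h(X)}]\le\exp\left\{-\varphi+\sqrt3\,\sigma\lambda\,w(T\cup\{0\})\right\}.
\]
\done

\end{document}
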